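# Satisfiable Max-k-CSP is NP-hard to approximate beyond O(k/2^k)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that NP has a nonadaptive PCP that reads $k$ bits, has perfect completeness, and has soundness $6k/2^k$. This is optimal up to the constant, so the approximation threshold of satisfiable Boolean Max-$k$-CSP is $\Theta(k/2^k)$. The best previous unconditional bound was $2^{\tilde O(k^{1/3})}/2^k$. The proof uses only the NP-hardness of Label Cover. We also obtain results over larger alphabets, and we show that almost every Boolean predicate is approximation resistant on satisfiable instances.

## 1. Introduction

How small can the soundness of a PCP for NP be if the verifier reads $k$ bits and always accepts a correct proof? For nonadaptive verifiers, this asks how well one can approximate a *satisfiable* Boolean constraint satisfaction problem whose constraints have arity $k$.

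### 1.1 Previous results

**Algorithms.** Charikar, Makarychev and Makarychev [CMM] gave an $\Omega(k/2^k)$-approximation. Bakshi [Ba] and Makarychev [Ma] recently obtained the ratio $(1-o(1))k/2^k$.

**Imperfect completeness.** With completeness $1-\varepsilon$, Samorodnitsky and Trevisan [ST] obtained soundness $O(k/2^k)$ from the Unique Games Conjecture. Chan [Cha] proved this unconditionally. These verifiers check linear equations, so Gaussian elimination prevents them from having perfect completeness.

**Perfect completeness.** The known results are the following.

| Source | Soundness | Kind of result |
|---|---|---|
| Håstad–Khot [HK] | $2^{O(\sqrt k)}/2^k$ | NP-hardness |
| Huang [Hu] | $2^{\tilde O(k^{1/3})}/2^k$ | NP-hardness |
| Chen [Che] | $O(k^3)/2^k$ | adaptive dictatorship test |
| Tamaki–Yoshida [TY] | $(2k+3)/2^k$, for infinitely many $k$ | dictatorship test |
| Bhangale–Khot–Thiruvenkatachari [BKT] | $(2k+1)/2^k$, for $k=2^r-1$ | dictatorship test |
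| Brakensiek–Guruswami [BG] | $\mathrm{poly}(k)/2^k$ | assumes the V Label Cover Conjecture |
| Braverman–Khot–Lifshitz–Minzer [BrKLM] | $(2k+1)/2^k+\varepsilon$, for $k=2^r-1$ | assumes the Rich 2-to-1 Conjecture with perfect completeness |

Chen asked whether his test could be turned into a PCP, even conditionally. Perfect completeness has recently been achieved for 4-to-1 games [FMW] and for 2-to-1 games [OA]. Those theorems do not provide the richness condition used in [BrKLM], and we do not use them.

### 1.2 New results

**Theorem 1.** *For every $k\ge5$ it is NP-hard to distinguish satisfiable Boolean $k$-CSP instances from instances in which every assignment satisfies at most a $6k/2^k$ fraction of the constraints. If $k$ is a power of two, the bound improves to $4k/2^k+\varepsilon$ for every $\varepsilon>0$. Moreover, NP has a nonadaptive $k$-query PCP with logarithmic randomness, completeness $1$ and soundness $6k/2^k$.*

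Thus perfect completeness costs at most three extra queries when $k$ is large. Our $(k+3)$-query verifier has soundness $(3/4+o(1))k/2^k$. By [Ba, Ma], this is below the soundness-to-completeness ratio of every nonadaptive $k$-query PCP for NP, unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

Theorem 1 follows from a general statement. Let $\Gamma$ be a finite abelian group of order $q\ge2$, and let $k\ge3$. A *literal* is an expression $X+\gamma$, where $X$ is a $\Gamma$-valued variable and $\gamma\in\Gamma$. An *instance* is a nonempty list of $k$-tuples of literals, each on $k$ distinct variables. We write $\gamma\mathbf 1=(\gamma,\dots,\gamma)$, and $\gamma e_i$ for the vector with $\gamma$ in position $i$ and zeros elsewhere.

- A subgroup $H\le\Gamma^k$ is *pairwise independent* if its projection to any two coordinates is all of $\Gamma^2$.
- A set $P\subseteq\Gamma^k$ is *homogeneous* if $\lambda x+\gamma\mathbf 1\in P$ for all $x\in P$, $\lambda\in\mathbb Z$ and $\gamma\in\Gamma$. For nonempty $P$ and $\Gamma=\mathbb F_2$, this says that $0\in P$ and $P$ is closed under complementation.
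- An *Abelian embedding* of $P$ consists of maps $\sigma_1,\dots,\sigma_k$ from $\Gamma$ to an abelian group, not all constant, with $\sum_i\sigma_i(x_i)=0$ for every $x\in P$.
- $P$ is *flexible* if, for each $i$, the set $\{\gamma: x,\ x+\gamma e_i\in P\text{ for some }x\}$ generates $\Gamma$.

A homogeneous flexible set has no Abelian embedding. Indeed, if $x,x+\gamma e_i\in P$, then translating both by multiples of $\mathbf 1$ shows that $\sigma_i$ is invariant under adding $\gamma$.

**Theorem 2.** *Suppose $P\subseteq\Gamma^k$ is homogeneous, contains a pairwise independent subgroup, and has no Abelian embedding. For every $\varepsilon>0$ there is a polynomial-time reduction from 3SAT to instances with these properties.*

- *If the formula is satisfiable, some assignment puts every tuple in $P$.*
- *Otherwise, under every assignment, the value of a random tuple is within total variation distance $\varepsilon$ of uniform on $\Gamma^k$.*

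For flexible $P$, the only external result used is the hardness of Label Cover. This case gives Theorem 1 and Corollaries 3 and 4. The general case, needed for Corollary 5, also uses an inverse theorem from [BhKLM].

**Corollary 3.** *For every prime power $q$ and every $k\ge 3$, NP has a nonadaptive $k$-query PCP over an alphabet of size $q$ with logarithmic randomness, perfect completeness and soundness $2kq^2/q^k$. If $q$ is a power of two and $k\ge q$, the soundness is $(2+\log_2q)kq/q^k$.*

The last bound is within a factor $O(\log q)$ of the algorithm in [MM].

Call $Q\subsetneq\mathbb F_2^k$ *approximation resistant on satisfiable instances* if, for every small $\varepsilon>0$, it is NP-hard to distinguish instances in which all tuples can be put in $Q$ from those in which at most a $|Q|/2^k+\varepsilon$ fraction can.

**Corollary 4.** *Let $Q\subseteq\mathbb F_2^k$ contain each point independently with probability $\rho\in[k^{-1/10},1/2]$. With probability tending to $1$ as $k\to\infty$, $Q$ is approximation resistant on satisfiable instances.*

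Resistance of random predicates was known for almost satisfiable instances [Hå09, Cha].

**Corollary 5.** *Let $P\subseteq\mathbb F_2^k$ be closed under complementation and contain a coset of a pairwise independent subspace. If $P$ lies in no affine hyperplane, then every $Q$ with $P\subseteq Q\subsetneq\mathbb F_2^k$ is approximation resistant on satisfiable instances.*

The hyperplane condition is necessary unless $\mathsf P=\mathsf{NP}$, because satisfiable instances of a hyperplane predicate are solved by Gaussian elimination.

### 1.3 The idea

A verifier that checks only membership in a subgroup $H$ can be fooled by a solution of a linear relaxation. Such a cheating proof has high Fourier degree, and the usual remedy is to add noise. But Chan's verifier reads a sum of many encodings. Adding noise to each summand makes the set of honest answers a large sumset.

We arrange the summands at the leaves of a tree and run the test at one random node $\tau$. Outside the subtree of $\tau$, all $k$ queries are equal. Inside it, they are cut into slices according to the labels on the path to $\tau$. Most slices carry the linear test, and a few carry only noise. An honest proof reads a single slice. Its possible answers therefore form a union of small sets, of total size $O(k)$.

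A cheating proof could also read a single slice and use the linear relaxation below $\tau$. However, each query on its own is uniformly distributed, so it reveals nothing about the depth of $\tau$. Along a root-to-leaf path, a Fourier character can pass from few slices to many only once. This cheat therefore works at only a small fraction of the depths.

Several ingredients have precedents. The final decoding follows Chan [Cha], with a hybrid argument in the style of Mossel [Mo]. Choosing the noise rate from many scales is due to Håstad [Hå01]. Lemma 8 is a covering argument in the sense of Khot and Safra [KS]. Trees of questions with rapidly growing branching, and a pigeonhole argument over their levels, appear in [OA] with a different test and analysis.

## 2. Preliminaries

A function is *1-bounded* if it is complex valued with absolute value at most $1$. Norms and Fourier coefficients are taken with respect to uniform probability measures.

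For a character $\beta=(\beta_j)_{j\in Y}$ of $\Gamma^Y$, let $|\beta|$ be the number of nontrivial components. Let $\mathbb E_j$ denote averaging over coordinate $j$. The influence of $j$ on $\phi:\Gamma^Y\to\mathbb C$ is
$$I_j(\phi)=\|\phi-\mathbb E_j\phi\|_2^2=\sum_{\beta:\ \beta_j\ne1}|\hat\phi(\beta)|^2 .$$

Let $\iota:\mathcal G'\to\mathcal G$ be a homomorphism of finite abelian groups, let $f:\mathcal G\to\mathbb C$, and put $f_x(r)=f(x+\iota r)$. Orthogonality of characters gives
$$\mathbb E_{x\in\mathcal G}\,|\widehat{f_x}(\beta)|^2=\sum_{\alpha:\ \alpha\circ\iota=\beta}|\hat f(\alpha)|^2. \tag{1}$$

Until Section 5, fix $P$ as in Theorem 2 and a pairwise independent subgroup $H\subseteq P$. An element $h$ of $P^Y$ or $H^Y$ is also viewed as a tuple $(h_1,\dots,h_k)$ of elements of $\Gamma^Y$.

**Lemma 6.** *For every $\eta>0$ there is $C=C(P,\eta)$ with the following property. For every finite set $N$, all 1-bounded $\phi_1,\dots,\phi_k$ on $\Gamma^N$, and every $i$,*
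$$\Big|\mathbb E_{\zeta\in P^N}\prod_l\phi_l(\zeta_l)\Big|\le\eta+C\Big(\sum_\beta2^{-|\beta|}|\hat\phi_i(\beta)|^2\Big)^{1/2}.$$

*Proof.* We claim that there are $\rho<1$ and $\delta_0>0$, depending only on $P$ and $\eta$, such that whenever the left side is at least $\eta$,
$$\sum_\beta\rho^{|\beta|}|\hat\phi_i(\beta)|^2\ge\delta_0. \tag{2}$$

Suppose first that $P$ is flexible. Choose $x\in P$ uniformly. Then choose $x'\in P$ uniformly among the points that agree with $x$ outside coordinate $i$. By homogeneity, $x_i$ is uniform and independent of $x'_i-x_i$. The support of this difference contains $0$ and generates $\Gamma$. So there is $\rho<1$ with $|\mathbb E\chi(x'_i-x_i)|\le\rho$ for every $i$ and every nontrivial character $\chi$.

Apply this resampling independently at each element of $N$ to obtain $\zeta'$ from $\zeta$. By Cauchy–Schwarz,
$$\Big|\mathbb E\prod_l\phi_l(\zeta_l)\Big|^2\le\mathbb E\,\phi_i(\zeta_i)\overline{\phi_i(\zeta'_i)}\le\sum_\beta\rho^{|\beta|}|\hat\phi_i(\beta)|^2 .$$
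This proves (2) with $\delta_0=\eta^2$.

For general $P$ we use [BhKLM, Theorem 1]. It says that if the support of a distribution $\mu$ on $k$-tuples has no Abelian embedding, then for every $\eta>0$ there is $\delta_0>0$ such that, for all large $n$, 1-bounded functions with $|\mathbb E_{\mu^{\otimes n}}\prod_l\phi_l|\ge\eta$ all have noise stability $\mathrm{Stab}_{1-\delta_0}(\phi_l)\ge\delta_0$. Take $\mu$ uniform on $P$, adding dummy coordinates if $N$ is small. The marginals of $\mu$ are uniform, so the conclusion is (2) with $\rho=1-\delta_0$.

Now choose $D$ with $\rho^D\le\delta_0/2$. Under (2), the Fourier weight of $\phi_i$ on $|\beta|\le D$ is at least $\delta_0/2$. With $C=(2^{D+1}/\delta_0)^{1/2}$, the right side of the lemma is then at least $1$. ∎

**Lemma 7.** *Let $\phi_1,\dots,\phi_k$ be 1-bounded functions on $\Gamma^Y$ with $\mathbb E\phi_1=0$. Then*
$$\Big|\mathbb E_{h\in H^Y}\prod_i\phi_i(h_i)\Big|\le\sum_{2\le i<l\le k}\ \sum_{j\in Y}\sqrt{I_j(\phi_1)I_j(\phi_i)I_j(\phi_l)} .$$

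*Proof.* Identify $Y$ with $\{1,\dots,|Y|\}$. Write $\phi_1=\sum_j\Delta_j$, where $\Delta_j=\mathbb E_1\cdots\mathbb E_{j-1}(\phi_1-\mathbb E_j\phi_1)$. Then $\mathbb E_j\Delta_j=0$ and $\|\Delta_j\|_2^2\le I_j(\phi_1)$.

Fix $j$. For $i\ge2$ put $a_i=(\mathbb E_j\phi_i)(h_i)$ and $b_i=\phi_i(h_i)-a_i$. Expand the product of the $a_i+b_i$ and group terms by their first two $b$-factors. With all indices in $\{2,\dots,k\}$,
$$\prod_{i}\phi_i(h_i)=\prod_ia_i+\sum_ib_i\prod_{r\ne i}a_r+\sum_{i<l}b_ib_l\prod_{r<l,\ r\ne i}a_r\prod_{r>l}\phi_r(h_r).$$

Multiply by $\Delta_j(h_1)$ and take expectations. Conditional on $h$ outside coordinate $j$, all the $a_r$ are constant, and $h_1(j),h_i(j)$ are independent and uniform. So the first two groups of terms contribute zero.

The vectors $h_1$ and $h_i$ are independent. Hence the term indexed by $(i,l)$ contributes at most
$$\|\Delta_j(h_1)b_i\|_2\,\|b_l\|_2=\|\Delta_j\|_2\|b_i\|_2\|b_l\|_2\le\sqrt{I_j(\phi_1)I_j(\phi_i)I_j(\phi_l)} .$$
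Sum over $i$, $l$ and $j$. ∎

**Lemma 8.** *Let $Y_1,\dots,Y_m$ be independent with law $\nu$, and let $\nu'\le M\nu$ be another probability law. Replacing a uniformly chosen $Y_j$ by an independent sample from $\nu'$ changes the expectation of any 1-bounded function of $(Y_1,\dots,Y_m)$ by at most $\sqrt{M/m}$.*

*Proof.* Let $g=d\nu'/d\nu$. The new joint law has density $\frac1m\sum_jg(Y_j)$ with respect to the old one. This density has mean $1$ and variance at most $\mathbb Eg^2/m\le M/m$. Apply Cauchy–Schwarz. ∎

**Lemma 9.** *Let $T\ge2$ be an integer and let $\theta$ be uniform in $\Theta=\{T^{-2},T^{-4},\dots,T^{-2T}\}$. Put*
$$\psi_\theta(d)=\big(1-(1-\theta)^d\big)(1-\theta/4)^d .$$
*Then $\mathbb E_\theta\psi_\theta(d)\le3/T$ for every integer $d\ge0$.*

*Proof.* We have $\psi_\theta(d)\le\min\{\theta d,\exp(-\theta d/4)\}$. At most one $\theta\in\Theta$ satisfies $1/T<\theta d\le T$. For every other $\theta$, the minimum is at most $2/T$. ∎

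## 3. The reduction

A Label Cover instance is a bipartite multigraph $(U,V,E)$ with alphabet $A$ on $U$, alphabet $B$ on $V$, and a map $\pi_e:A\to B$ for each edge. A labeling satisfies $e=(u,v)$ if $\pi_e$ sends the label of $u$ to the label of $v$. The *value* is the largest fraction of edges satisfied by a labeling.

We use the following consequence of the PCP and parallel repetition theorems [AS, ALMSS, Raz]. For every $\delta>0$ there is $R$ such that it is NP-hard to distinguish value $1$ from value at most $\delta$, with $|A|,|B|\le R$.

### Parameters and the tree

Assume $\varepsilon<1$. Choose, in this order,
$$\eta=\frac{\varepsilon}{5k^2q^k},\qquad C=C(P,\eta),\qquad T=\Big\lceil\frac{(C+1)^2}{\eta^2}\Big\rceil,\qquad\delta=\eta^2T^{-6T},\qquad R=R(\delta).$$

Set $L_T=1$. For $t=T-1,\dots,0$, set
$$m_t=2T\,q^{2L_{t+1}R^T},\qquad L_t=m_tL_{t+1}.$$
Fix the rooted tree of depth $T$ in which every node at depth $t<T$ has $m_t$ children. A node at depth $t$ has $L_t$ leaves in its subtree. The tree has constant size.

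### Placements, cells and slices

A *placement* $w$ assigns a vertex $w_\sigma\in U\cup V$ to every non-root node $\sigma$. In a *random placement*, each $w_\sigma$ is independently a uniformly random endpoint of a uniformly random edge.

Given $w$ and a node $\tau$, let $X_\tau$ be the product of the alphabets of the vertices placed on the path from the root to $\tau$, including $\tau$. For the root, $X_\tau$ is a single point.

A *cell* is a pair $(\ell,\mathbf a)$, where $\ell$ is a leaf and $\mathbf a\in X_\ell$. It is *below* $\tau$ if $\ell$ is in the subtree of $\tau$. For $z\in X_\tau$, the *slice* $[\tau,z]$ consists of the cells $(\ell,\mathbf a)$ below $\tau$ for which $\mathbf a$ begins with $z$. These slices partition the cells below $\tau$.

A *table* is a function from cells to $\Gamma$. Tables form a group $\mathcal T_w$. Let $\gamma1_\ell$ be the table equal to $\gamma$ on the cells of leaf $\ell$ and zero elsewhere.

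Let $e=(u,v)$ be an edge. Suppose placements $w^u,w^v$ agree except at a node $\sigma$, where they have $u$ and $v$ respectively. Applying $\pi_e$ to the label at $\sigma$ maps cells of $w^u$ to cells of $w^v$, leaving cells not below $\sigma$ unchanged. Composition with this map is a homomorphism
$$\pi^*:\mathcal T_{w^v}\to\mathcal T_{w^u},$$
which we call *pullback*.

### Variables

For every $i\in[k]$, placement $w$ and table $x\in\mathcal T_w$, the proof has an entry $F_{i,w}(x)\in\Gamma$. We impose all equations of the forms
$$F_{i,w}(x+\gamma1_\ell)=F_{i,w}(x)+\gamma, \tag{F1}$$
$$F_{i,w^u}(\pi^*x)=F_{i,w^v}(x). \tag{F2}$$

There are polynomially many equations, each of the form $X=X'+\gamma$. We check their consistency by traversing the connected components of the graph they define.

If they are inconsistent, we output the instance consisting of all $q^k$ shifts of one tuple of distinct variables. It satisfies the second conclusion of Theorem 2. We show below that this case cannot occur when the Label Cover value is $1$.

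Otherwise we keep one variable per component. Every entry is then a literal, and assignments correspond exactly to proofs satisfying (F1) and (F2). Entries with different $i$ use different variables.

### The test

1. Choose a random placement $w$, a uniform $\theta\in\Theta$, a uniform $t\in\{0,\dots,T-1\}$, and a uniform node $\tau$ at depth $t$.
2. For every cell $\kappa$, choose $y(\kappa)\in\Gamma$, $\lambda(\kappa)\in\mathbb Z/q\mathbb Z$ and $c(\kappa)\in H$, independently and uniformly.
3. Put each $z\in X_\tau$ into a set $N$ independently with probability $\theta$. Choose $\zeta\in P^N$ uniformly.
4. For $i\in[k]$ define the table
$$x_i(\kappa)=\begin{cases}y(\kappa)&\text{if }\kappa\text{ is not below }\tau,\\ c_i(\kappa)&\text{if }\kappa\in[\tau,z]\text{ and }z\notin N,\\ y(\kappa)+\lambda(\kappa)\zeta_i(z)&\text{if }\kappa\in[\tau,z]\text{ and }z\in N.\end{cases}$$
5. Output the tuple $\big(F_{1,w}(x_1),\dots,F_{k,w}(x_k)\big)$.

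All probabilities have a common denominator of size $O(|E|^{O(1)})$. Listing outcomes with the corresponding multiplicities gives an unweighted instance in deterministic polynomial time.

### Completeness

Suppose a labeling satisfies every edge. For a placement $w$, let $\mathbf a_\ell\in X_\ell$ list the labels on the path to $\ell$, and set
$$F_{i,w}(x)=\sum_\ell x(\ell,\mathbf a_\ell).$$
This satisfies (F1) and (F2), so the equations are consistent.

All the cells $(\ell,\mathbf a_\ell)$ below $\tau$ lie in one slice $[\tau,z]$. If $z\notin N$, the output is $h+\gamma\mathbf 1$ for some $h\in H$ and $\gamma\in\Gamma$. If $z\in N$, it is $\lambda_0\zeta(z)+\gamma\mathbf 1$ for some integer $\lambda_0$ and $\gamma\in\Gamma$. By homogeneity, the output always lies in $P$.

## 4. Soundness

Assume the Label Cover value is at most $\delta$, and fix a proof satisfying (F1) and (F2). Fix characters $\chi_1,\dots,\chi_k$ of $\Gamma$, not all trivial. After renumbering coordinates, assume $\chi_1\ne1$. Put
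$$f_{i,w}=\chi_i\circ F_{i,w},\qquad\Lambda_0=\mathbb E\prod_if_{i,w}(x_i).$$
We will prove $|\Lambda_0|\le5k^2\eta$. This suffices, because the total variation distance from uniform is at most $q^k$ times the largest such bias.

A character $\alpha$ of $\mathcal T_w$ assigns a character $\alpha_\kappa$ of $\Gamma$ to each cell. Its *support* is the set of cells with $\alpha_\kappa\ne1$. We use two degrees:

- $d_\tau(\alpha)$ is the number of slices $[\tau,z]$ that meet the support.
- For a leaf $\ell$ in the subtree of $\tau$, $d_{\tau,\ell}(\alpha)$ is the number of slices $[\tau,z]$ that meet the support in a cell of leaf $\ell$.

If $\sigma$ is the child of $\tau$ on the path to $\ell$, then
$$d_{\tau,\ell}(\alpha)\le d_\tau(\alpha),\qquad d_{\tau,\ell}(\alpha)\le d_{\sigma,\ell}(\alpha). \tag{3}$$

Let $S_\tau$ be the averaging operator that, independently for each slice $[\tau,z]$, resamples the whole slice with probability $\theta$. Let $S_{\tau,\ell}$ do the same using only the cells of leaf $\ell$. These operators preserve 1-boundedness and commute with translations. They multiply the Fourier coefficient at $\alpha$ by $(1-\theta)^{d_\tau(\alpha)}$ and $(1-\theta)^{d_{\tau,\ell}(\alpha)}$ respectively.

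Write $G_{i,w}=S_\tau f_{i,w}$. This function depends on $\tau$ and $\theta$. The function $f_{i,w}$ depends on neither.

### Step 1: smoothing at τ

Let $\Lambda_1=\mathbb E\prod_iG_{i,w}(x_i)$. We claim that
$$|\Lambda_0-\Lambda_1|\le k\big(2\eta+C\sqrt{3/T}\big)\le4k\eta. \tag{4}$$

Replace the factors one at a time. The $i$th difference has $\Delta=f_{i,w}-G_{i,w}$ in position $i$ and 1-bounded functions in all other positions.

Fix all random choices except $\zeta$. Then $x_l=x_l^0+\iota\zeta_l$ for each $l$, where $x^0_l$ is the table obtained with $\zeta=0$. Here $\iota:\Gamma^N\to\mathcal T_w$ is given by $(\iota r)(\kappa)=\lambda(\kappa)r(z)$ for $\kappa\in[\tau,z]$ with $z\in N$, and by zero on other cells.

Apply Lemma 6 with $\Delta/2$ in position $i$. In the notation of (1), the expectation over $\zeta$ has absolute value at most $2\eta+C\sqrt W$, where
$$W=\sum_\beta2^{-|\beta|}\big|\widehat{\Delta_{x_i^0}}(\beta)\big|^2 .$$
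Given $\lambda$ and $N$, the table $x^0_i$ is uniform. So by (1), for fixed $w,\tau,\theta$,
$$\mathbb EW=\sum_\alpha|\hat\Delta(\alpha)|^2\ \mathbb E_{\lambda,N}\,2^{-|\alpha\circ\iota|}.$$

For $z\in N$, the $z$-component of $\alpha\circ\iota$ is $\prod_{\kappa\in[\tau,z]}\alpha_\kappa^{\lambda(\kappa)}$. If the slice meets the support of $\alpha$, this is uniform on a nontrivial group of characters. Thus each slice meeting the support contributes to $|\alpha\circ\iota|$ independently with probability at least $\theta/2$. Therefore
$$\mathbb E_{\lambda,N}\,2^{-|\alpha\circ\iota|}\le(1-\theta/4)^{d_\tau(\alpha)}.$$
Since $\hat\Delta(\alpha)=(1-(1-\theta)^{d_\tau(\alpha)})\hat f_{i,w}(\alpha)$, we get
$$\mathbb EW\le\sum_\alpha|\hat f_{i,w}(\alpha)|^2\,\psi_\theta(d_\tau(\alpha)).$$
By Lemma 9 and Parseval, the average of this over $\theta$ is at most $3/T$. Jensen's inequality gives (4).

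### Step 2: removing the noise slices

Let $\bar x_i$ equal $c_i$ below $\tau$ and $y$ elsewhere. Put $\Lambda_2=\mathbb E\prod_iG_{i,w}(\bar x_i)$.

Given $N$, the tables $x_i$ and $\bar x_i$ are uniform. They are independent on the slices indexed by $N$ and equal elsewhere. So for fixed $w,\tau,\theta$,
$$\mathbb E|G_{i,w}(x_i)-G_{i,w}(\bar x_i)|^2=2\sum_\alpha|\hat f_{i,w}(\alpha)|^2(1-\theta)^{2d_\tau(\alpha)}\big(1-(1-\theta)^{d_\tau(\alpha)}\big).$$
The multiplier inside the sum is at most $\psi_\theta(d_\tau(\alpha))$. Lemma 9 and Cauchy–Schwarz give
$$|\Lambda_1-\Lambda_2|\le k\sqrt{6/T}\le3k\eta. \tag{5}$$

### Step 3: inserting a Label Cover edge

Consider the following experiment. Choose $\theta$ and $\tau$ as before, a uniform child $\sigma$ of $\tau$, and a uniform edge $e=(u,v)$. Choose a random placement at all non-root nodes other than $\sigma$, and extend it to $w^u$ and $w^v$. Write $w^{(1)}=w^v$, and $w^{(i)}=w^u$ for $i\ge2$.

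Let $Z$ be the group of tuples $\xi=(\xi_1,\dots,\xi_k)$, with $\xi_i\in\mathcal T_{w^{(i)}}$, such that
$$(\pi^*\xi_1,\xi_2,\dots,\xi_k)(\kappa)\in\begin{cases}H&\text{if }\kappa\text{ is below }\tau,\\ \{\gamma\mathbf 1:\gamma\in\Gamma\}&\text{otherwise.}\end{cases}$$
Choose $\xi\in Z$ uniformly. Equivalently, choose $\xi_1$ uniformly and then fill in the other tables cell by cell, uniformly subject to this condition. Pairwise independence of $H$ gives the following property.

**(I)** Each $\xi_i$ is uniform in $\mathcal T_{w^{(i)}}$. For each $i\ge2$, conditional on all entries of $\xi$ not below $\sigma$, the parts of $\xi_1$ and $\xi_i$ below $\sigma$ are independent and uniform.

Put $\Lambda_3=\mathbb E\prod_iG_{i,w^{(i)}}(\xi_i)$. We claim that
$$|\Lambda_2-\Lambda_3|\le1/\sqrt T\le\eta. \tag{6}$$

To prove this, expand the operators in $\Lambda_2$. For each $i$, independently choose a uniform table $y_i$ and a set $N_i\subseteq X_\tau$ containing each element independently with probability $\theta$. Let $x'_i$ be $\bar x_i$ overwritten by $y_i$ on the slices indexed by $N_i$. Then
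$$\Lambda_2=\mathbb E\prod_if_{i,w}(x'_i).$$

Fix $\theta$, $\tau$, the placement at all nodes that are not strict descendants of $\tau$, the entries of $y$ not below $\tau$, and $N_1,\dots,N_k$. The remaining relevant randomness consists of one block for each child of $\tau$. The block of a child contains the placement on its subtree and the entries of $c,y_1,\dots,y_k$ below it. After identifying the subtrees, these $m_t$ blocks are independent with a common law $\nu$.

Define another block law $\nu'$ as follows. Choose a uniform edge $e=(u,v)$ and place $u$ at the child. Choose the rest of the block as before, but, given the edge and the placement, condition the entries of $c_1$ and $y_1$ in this block to be pullbacks along $e$.

A block has at most $L_{t+1}R^T$ cells. The conditioning event holds whenever $c_1$ and $y_1$ vanish on the block, so it has probability at least $q^{-2L_{t+1}R^T}$. Always placing a left endpoint at the child costs another factor $2$. Hence
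$$\nu'\le2q^{2L_{t+1}R^T}\nu=(m_t/T)\,\nu .$$
By Lemma 8, giving a uniformly random child $\sigma$ the law $\nu'$ changes the expectation by at most $1/\sqrt T$.

In the changed experiment, $(\bar x_1,\dots,\bar x_k)$ has the law of $(\pi^*\xi_1,\xi_2,\dots,\xi_k)$, and $y_1$ has the law of the pullback of an independent uniform table. Pullback at $\sigma$ commutes with overwriting slices at $\tau$. So by (F2), averaging the first factor over $N_1$ and $y_1$ gives $G_{1,w^v}(\xi_1)$. Each other factor averages to $G_{i,w^u}(\xi_i)$. The changed expectation is therefore $\Lambda_3$, which proves (6).

### Step 4: smoothing one level lower

In the experiment of Step 3, also choose a uniform leaf $\ell$ in the subtree of $\sigma$. Put
$$K_{i,w}=S_{\sigma,\ell}G_{i,w},\qquad\Lambda_4=\mathbb E\prod_iK_{i,w^{(i)}}(\xi_i).$$
We claim that
$$|\Lambda_3-\Lambda_4|\le k\sqrt{8/T}\le3k\eta. \tag{7}$$

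By (I) and Cauchy–Schwarz, the left side is at most
$$\sum_i\big(\mathbb E\|G_{i,w^{(i)}}-K_{i,w^{(i)}}\|_2^2\big)^{1/2}.$$
Given $\theta,\tau,\sigma,\ell$, the placement $w^{(i)}$ is a random placement conditioned on an event of probability $1/2$. So it suffices to prove
$$\mathbb E\|G_{i,w}-K_{i,w}\|_2^2\le4/T \tag{8}$$
for a random placement $w$ independent of $\theta,\tau,\sigma,\ell$.

We can sample the nodes by first choosing a uniform leaf $\ell$, with root-to-leaf path $\tau_0,\dots,\tau_T$. We then choose $t$ independently and set $\tau=\tau_t$ and $\sigma=\tau_{t+1}$.

Fix $w$, $\ell$ and a character $\alpha$, and put $b_t=(1-\theta)^{d_{\tau_t,\ell}(\alpha)}$. By (3),
$$1\ge b_0\ge b_1\ge\dots\ge b_T\ge0 .$$
Again by (3), the coefficient of $|\hat f_{i,w}(\alpha)|^2$ in $\|G_{i,w}-K_{i,w}\|_2^2$ is
$$\begin{aligned}(1-\theta)^{2d_{\tau_t}(\alpha)}(1-b_{t+1})^2&\le b_t(1-b_{t+1})\\&=b_t(1-b_t)+b_t(b_t-b_{t+1})\\&\le\psi_\theta\big(d_{\tau_t,\ell}(\alpha)\big)+(b_t-b_{t+1}).\end{aligned}$$

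For each $t$, the first term averages to at most $3/T$ over $\theta$. For each $\theta$, the second term telescopes and averages to at most $1/T$ over $t$. The weights $|\hat f_{i,w}(\alpha)|^2$ sum to $1$ and depend on neither $t$ nor $\theta$. This proves (8), and hence (7).

### Step 5: decoding

We show that
$$|\Lambda_4|\le k^2\eta. \tag{9}$$

Fix $\theta,\tau,\sigma,\ell$, the placement at all nodes other than $\sigma$, and all entries of $\xi$ not below $\sigma$. These data are independent of the edge $e=(u,v)$. It suffices to prove the bound conditional on them.

Each $K_{i,w^{(i)}}$ is now a function of the entries below $\sigma$. Denote it by $K_1^v$ if $i=1$, and by $K_i^u$ if $i\ge2$. It depends on the edge only through the indicated vertex. It is obtained by applying $S_{\sigma,\ell}$ to a 1-bounded function.

For $z\in X_\tau$ and $a\in A$, let $J_i^u(z,a)$ be the sum of $|\widehat{K_i^u}(\alpha)|^2$ over the characters $\alpha$ whose support meets $[\sigma,(z,a)]$ in a cell of leaf $\ell$. Define $J_1^v(z,b)$ for $b\in B$ in the same way. By Parseval and the inequality $d(1-\theta)^{2d}\le1/\theta$,
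$$\sum_{z,a}J_i^u(z,a)\le1/\theta,\qquad\sum_{z,b}J_1^v(z,b)\le1/\theta. \tag{10}$$

Fix $i\ge2$. Label the vertices independently, giving $u$ the label $a$ with probability at least $\theta\sum_zJ_i^u(z,a)$ and giving $v$ the label $b$ with probability at least $\theta\sum_zJ_1^v(z,b)$. This is possible by (10). The expected fraction of satisfied edges is at most $\delta$, so
$$\mathbb E_e\sum_{z,a}J_i^u(z,a)\,J_1^v(z,\pi_e(a))\le\delta/\theta^2. \tag{11}$$

Now fix $e$ and put $Y=X_\tau\times B$. For $r\in\Gamma^Y$, let $\iota_1r\in\mathcal T_{w^v}$ equal $r(z,b)$ on the cells of leaf $\ell$ in $[\sigma,(z,b)]$, and zero on all other leaves. For $i\ge2$ put $\iota_ir=\pi^*\iota_1r$.

For every $h\in H^Y$, the tuple $(\iota_1h_1,\dots,\iota_kh_k)$ belongs to $Z$ and is supported below $\sigma$. Adding it to $\xi$ therefore preserves the conditional distribution of $\xi$. So the conditional value of $\Lambda_4$ equals
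$$\mathbb E_{e,\xi}\ \mathbb E_{h\in H^Y}\prod_i\phi_i(h_i),\qquad\text{where }\ \phi_i(r)=K_{i,w^{(i)}}(\xi_i+\iota_ir).$$

Adding $\gamma$ to every coordinate of $r$ adds $\gamma1_\ell$ to $\iota_1r$. By (F1), and because smoothing commutes with translations, this multiplies $\phi_1(r)$ by $\chi_1(\gamma)$. Since $\chi_1\ne1$, we have $\mathbb E\phi_1=0$.

Lemma 7 and Cauchy–Schwarz now bound the absolute value of the conditional expectation by
$$\sum_{2\le i<l\le k}\Big(\mathbb E_{e,\xi}\sum_{j\in Y}I_j(\phi_1)I_j(\phi_i)\Big)^{1/2}\Big(\mathbb E_{e,\xi}\sum_{j\in Y}I_j(\phi_l)\Big)^{1/2}. \tag{12}$$

For fixed $e$, identity (1) and property (I) give
$$\mathbb E_\xi I_{(z,b)}(\phi_1)\le J_1^v(z,b),\qquad\mathbb E_\xi I_{(z,b)}(\phi_i)\le\sum_{a\in\pi_e^{-1}(b)}J_i^u(z,a)\quad(i\ge2).$$
Indeed, the $(z,b)$-component of $\alpha\circ\iota_i$ is trivial unless the support of $\alpha$ meets one of the corresponding slices at leaf $\ell$.

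By (I), the random functions $\phi_1$ and $\phi_i$ are independent given $e$. So the first expectation in (12) is at most $\delta/\theta^2$, by (11). The second is at most $1/\theta$, by (10). Since $\theta\ge T^{-2T}$, expression (12) is at most $k^2\sqrt{\delta/\theta^3}\le k^2\eta$. This proves (9).

Combining (4), (5), (6), (7) and (9),
$$|\Lambda_0|\le(k^2+10k+1)\eta\le5k^2\eta .$$
This completes the proof of Theorem 2. ∎

## 5. Consequences

If $P$ satisfies the hypotheses of Theorem 2 and $Q\supseteq P$, the reduction gives completeness $1$ and soundness $|Q|/q^k+\varepsilon$ for the predicate $Q$. The same holds for translates of $P$, by shifting literals.

### Proof of Theorem 1 and Corollary 3

Let $q=p^n$ with $p$ prime, and let $\Gamma=\mathbb F_p^n$, with basis $\gamma_1,\dots,\gamma_n$. Let $r$ be least with $p^r\ge\max\{k,q\}$. Choose distinct $s_1,\dots,s_k\in\mathbb F_{p^r}$ and a linear surjection $L:\mathbb F_{p^r}\to\Gamma$. Define
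$$H=\big\{(L(as_i)+\gamma)_{i\in[k]}:a\in\mathbb F_{p^r},\ \gamma\in\Gamma\big\},$$
$$P=H\cup\big\{\gamma\mathbf 1+\lambda\gamma_je_i:\ \gamma\in\Gamma,\ \lambda\in\mathbb F_p\setminus\{0\},\ j\in[n],\ i\in[k]\big\}.$$

For $i\ne l$, the map $a\mapsto L(a(s_i-s_l))$ is onto $\Gamma$, so $H$ is pairwise independent. The set $P$ is homogeneous and flexible, and
$$|P|\le qp^r+n(p-1)kq .$$

We always have $p^r\le kq$ and $n(p-1)<q$, so $|P|<2kq^2$. If $p=2$ and $k\ge q$, then $2^r<2k$, so $|P|<(n+2)kq$.

For $q=2$, the set $P$ consists of a punctured first-order Reed–Muller code, the $k$ unit vectors, and their complements. It has fewer than $6k$ points, and at most $4k$ points when $k$ is a power of two.

Apply Theorem 2. The PCP verifier runs the reduction, picks a tuple, and accepts if its value lies in $P$. The strict inequalities absorb $\varepsilon$, as well as the arbitrarily small error from sampling a tuple with $O(\log|E|)$ random bits. ∎

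### Proof of Corollary 4

We use the second moment method, as in [Hå09]. The set $P=Q\cap(Q+\mathbf 1)$ is closed under complementation. For each $i$, the cube splits into $2^{k-2}$ cosets of $\{0,\mathbf 1,e_i,\mathbf 1+e_i\}$. Each lies in $Q$ independently with probability $\rho^4$. So $P$ is flexible with probability $1-o(1)$. Also $Q\ne\mathbb F_2^k$ with probability $1-o(1)$.

It remains to find in $Q$ a coset of a pairwise independent subspace containing $\mathbf 1$. Such a coset lies in $P$. Translating it to the origin then puts $P$ in the setting of Theorem 2.

Let $r=\lceil\log_2k\rceil$. For an injection $s:[k]\to\mathbb F_2^r$, let
$$H_s=\{\varphi\circ s:\ \varphi:\mathbb F_2^r\to\mathbb F_2\text{ affine}\}.$$
This subspace is pairwise independent and contains $\mathbf 1$. Since $k>2^{r-1}$, it has exactly $2^{r+1}<4k$ elements.

Let $\mathcal C=x+H_s$ with $x$ and $s$ uniform, and put $W=\rho^{-2^{r+1}}\Pr_{\mathcal C}[\mathcal C\subseteq Q]$. For an independent copy $\mathcal C'=x'+H_{s'}$,
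$$\mathbb E_QW=1,\qquad\mathbb E_QW^2=\mathbb E\,\rho^{-|\mathcal C\cap\mathcal C'|}.$$
Given $s$ and $s'$, the cosets meet with probability at most $16k^22^{-k}$. If they meet, their intersection has size $|H_s\cap H_{s'}|=2^{d+1}$ for some $0\le d\le r$.

Fix $s$. If $|H_s\cap H_{s'}|=2^{d+1}$, extend $\mathbf 1$ to a basis of the intersection. The $d$ added vectors lie in $H_s$ and are the components of $\Phi\circ s'$ for an affine surjection $\Phi:\mathbb F_2^r\to\mathbb F_2^d$. There are at most $(4k)^{2d}$ choices of these vectors and of $\Phi$. For each choice, the probability over $s'$ is at most
$$\frac{(2^{r-d})^k}{2^r(2^r-1)\cdots(2^r-k+1)}\le(\mathrm e\,2^{-d})^k,$$
because the denominator is at least $(2^r/\mathrm e)^k$. Hence
$$\mathbb E_QW^2\le1+16k^22^{-k}\sum_{d=0}^r\rho^{-2^{d+1}}\min\big\{1,(4k)^{2d}(\mathrm e\,2^{-d})^k\big\}.$$

The terms with $2^d\le\sqrt k$ are at most $k^{\sqrt k/5}=2^{o(k)}$. The others are at most $k^{0.4k}(4k)^{2r}(\mathrm e/\sqrt k)^k=o(1)$. So $\mathbb E_QW^2=1+o(1)$, and Chebyshev's inequality gives $W>0$ with probability $1-o(1)$. ∎

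### Proof of Corollary 5

Translate $P$ so that it contains a pairwise independent subspace $H$. It is then homogeneous. View $P$ as a subset of $\{0,1\}^k\subset\mathbb Z^k$, and let $\mathcal L$ be the lattice it generates. By pairwise independence,
$$\sum_{x\in H}(2x_i-1)\,x=\frac{|H|}2e_i\qquad\text{for every }i .$$
Thus $\mathbb Z^k/\mathcal L$ is a finite 2-group. If it were nontrivial, it would map onto $\mathbb F_2$, and $P$ would lie in a hyperplane. Hence $\mathcal L=\mathbb Z^k$.

Suppose $\sum_i\sigma_i(x_i)=0$ on $P$. Subtracting the equation for $x=0$ shows that the homomorphism $x\mapsto\sum_ix_i(\sigma_i(1)-\sigma_i(0))$ vanishes on $\mathcal L=\mathbb Z^k$. So every $\sigma_i$ is constant. Therefore $P$ has no Abelian embedding, and Theorem 2 applies. ∎

## 6. Open questions

The leading constant for satisfiable Boolean Max-$k$-CSP remains open. It lies between $1-o(1)$ and $6$, and it is at most $4$ when $k$ is a power of two. We also do not know whether homogeneity can be removed from Theorem 2. Finally, the reduction is polynomial for fixed $k$ and $\varepsilon$, but its exponent is a tower of height about $T$. A more efficient construction would be needed to let $k$ grow at a useful rate with the input size.

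## References

- [ALMSS] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45 (1998).
- [AS] S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM* 45 (1998).
- [Ba] A. Bakshi. On the approximability of Boolean Max-$k$-CSP. arXiv:2608.05331.
- [BG] J. Brakensiek, V. Guruswami. The quest for strong inapproximability results with perfect completeness. APPROX 2017.
- [BhKLM] A. Bhangale, S. Khot, Y. P. Liu, D. Minzer. On approximability of satisfiable $k$-CSPs: VII. arXiv:2411.15136.
- [BKT] A. Bhangale, S. Khot, D. Thiruvenkatachari. An improved dictatorship test with perfect completeness. arXiv:1702.04748.
- [BrKLM] M. Braverman, S. Khot, N. Lifshitz, D. Minzer. An invariance principle for the multi-slice, with applications. FOCS 2021.
- [Cha] S. O. Chan. Approximation resistance from pairwise-independent subgroups. *J. ACM* 63 (2016).
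- [Che] V. Chen. A hypergraph dictatorship test with perfect completeness. arXiv:0811.1922.
- [CMM] M. Charikar, K. Makarychev, Y. Makarychev. Near-optimal algorithms for maximum constraint satisfaction problems. *ACM Trans. Algorithms* 5 (2009).
- [FMW] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
- [Hå01] J. Håstad. Some optimal inapproximability results. *J. ACM* 48 (2001).
- [Hå09] J. Håstad. On the approximation resistance of a random predicate. *Comput. Complexity* 18 (2009).
- [HK] J. Håstad, S. Khot. Query efficient PCPs with perfect completeness. *Theory of Computing* 1 (2005).
- [Hu] S. Huang. Approximation resistance on satisfiable instances for sparse predicates. *Theory of Computing* 10 (2014).
- [KS] S. Khot, M. Safra. A two-prover one-round game with strong soundness. *Theory of Computing* 9 (2013).
- [Ma] Y. Makarychev. Sharp analysis of Gaussian rounding for Boolean Max $k$-CSP. arXiv:2608.07800.
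- [MM] K. Makarychev, Y. Makarychev. Approximation algorithm for non-Boolean Max $k$-CSP. arXiv:1206.3603.
- [Mo] E. Mossel. Gaussian bounds for noise correlation of functions. *Geom. Funct. Anal.* 19 (2010).
- [OA] OpenAI. Perfect completeness for 2-to-1 games. Preprint, September 2026, github.com/openai/math.
- [Raz] R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27 (1998).
- [ST] A. Samorodnitsky, L. Trevisan. Gowers uniformity, influence of variables, and PCPs. STOC 2006.
- [TY] S. Tamaki, Y. Yoshida. A query efficient non-adaptive long code test with perfect completeness. *Random Structures & Algorithms* 47 (2015).
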